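\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\eps{\varepsilon}
\def\db{\bar\partial}
\def\cst{c_B^{\rm st}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Holomorphic Spheres and the Stable Symplectic Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\it {\bf Abstract:} We show that, after multiplication by a
Euclidean space of high enough dimension, holomorphic spheres are the only
obstruction to embedding a symplectic ball into a closed symplectic manifold.
As applications, we obtain the stable form of Biran's conjecture and compute
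the stable Gromov width of every projective manifold.}

\section{Introduction and Results}

How large a ball fits symplectically into a given manifold? Gromov bounded its
size by the area of a holomorphic sphere through its center. In this paper we
prove that this bound becomes exact after stabilization. We first review the
notions involved and what is known about them.

\subsection{Symplectic Capacities}

The {\it symplectic radius}, or Gromov width, of a symplectic manifold
$(M^{2n},\omega)$ is
$$c_B(M)=\sup\{\pi r^2 : B^{2n}(r)\ \text{embeds symplectically into}\ M\}.$$
It is the smallest normalized symplectic capacity.

Some other capacities are known to be carried by a geometric object. The
Ekeland--Hofer--Zehnder capacity of a convex body is the least symplectic area
of a closed characteristic on its boundary. Artstein-Avidan and
Ostrover~\cite{AO} used a dual form of this description to prove a
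Brunn--Minkowski inequality, and left open whether other capacities satisfy
one. No comparable description of $c_B$ is known. It agrees with the
Ekeland--Hofer--Zehnder capacity on symmetric polar products~\cite{O1}, but not
on all convex bodies~\cite{HO}.

\subsection{Holomorphic Spheres}

From now on $M$ is closed. An almost complex structure $J$ is {\it tame} if
$\omega(v,Jv)>0$ for $v\ne0$. A {\it $J$-sphere} is a non-constant
$J$-holomorphic map $u:\CP^1\to M$, and its area is $\int u^*\omega$. For
$p\in M$, let $a(J,p)$ be the infimum of the areas of the $J$-spheres through
$p$, with $\inf\emptyset=\infty$. Let $a(M)$ be the supremum of $a(J,p)$ over
all $p$ and all tame $J$. Choosing $J$ to be standard on an embedded ball gives
Gromov's inequality~\cite{G}
\begin{equation}\label{gromov}
c_B(M)\le a(M).
\end{equation}

Lower bounds for $c_B$ have required additional structure. They come from
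blow-ups and the K\"ahler cone~\cite{MP,LMS,EV}, from the theory of
four-manifolds (see~\cite{Bi}), and from constructions in particular
targets, such as the recent solution of the packing problem for balls of
dimension at least six~\cite{O2}. Biran~\cite{Bi} conjectured that
$c_B(M)\ge1$ whenever $[\omega]$ is integral. For a polarized projective
manifold of complex dimension $n$, the results of~\cite{EKL,MP} give
$c_B\ge1/n$. Eliashberg~\cite{El} has proposed, as a general principle, that a
symplectic construction should be possible unless holomorphic curves forbid it.

\subsection{Stabilization}

Inequality~\eqref{gromov} cannot be reversed, since $c_B$ is also bounded in
terms of the volume. To remove this obstruction, define the {\it stable
symplectic radius}
$$\cst(M)=\sup_{m\ge0}c_B(M\times\C^m).$$
Stabilization does change the problem. Polterovich observed that
$T^2\times\C$ contains arbitrarily large balls, and Guth~\cite{Gu} built his
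embeddings of polydiscs on a related construction. Stabilized embeddings of
ellipsoids and stabilized packings are studied in~\cite{HK,CH,SY}. In these
works the obstructions which survive come from curves of genus zero.

\subsection{Main Results}

Our main result is a converse to Gromov's inequality.

\begin{theorem}\label{MT}
Let $(M,\omega)$ be a closed symplectic manifold, $J$ a tame almost complex
structure, and $p\in M$. Then
$$\cst(M)\ge a(J,p).$$
\end{theorem}

Thus it is enough to find one $J$ and one point through which no small sphere
passes. No integrability, genericity or semipositivity is assumed. Together
with~\eqref{gromov}, the theorem characterizes $\cst$.

\begin{theorem}\label{MT2}
For every closed symplectic manifold $M$,
$$\cst(M)=\sup_{m\ge0,\ R>0}a\bigl(M\times\C^m/R\mathbb Z^{2m}\bigr).$$
\end{theorem}

The first application contains the stable form of Biran's conjecture.

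\begin{corollary}\label{cor-top}
The number $\cst(M)$ is at least the infimum of $\omega(A)$ over the spherical
homology classes $A$ with $\omega(A)>0$ and $c_1(A)\ge2$. In particular,
$\cst(M)\ge1$ if $[\omega]$ is integral, and $\cst(M)=\infty$ if $[\omega]$ or
$c_1$ vanishes on $\pi_2(M)$.
\end{corollary}

Recall that a rational curve $u:\CP^1\to X$ in a projective manifold is
{\it free} if $u^*TX$ is generated by its sections, and that $X$ is uniruled
exactly when it contains a free curve.

\begin{corollary}\label{cor-proj}
Let $X$ be a complex projective manifold with a K\"ahler form $\omega$. Then
$\cst(X,\omega)$ is the least area of a free rational curve in $X$. In
particular, $\cst(X,\omega)$ is finite if and only if $X$ is uniruled.
\end{corollary}

The upper bound here is known; it follows from work of Koll\'ar and
Ruan~\cite{K2,Ru,BC}. The lower bound is the new part. For example, a cubic
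surface in $\CP^3$, with lines of area $1$, has $c_B\le\sqrt3$ by volume, and
$\cst=2$.

Minimal rational curves therefore play for $\cst$ the role of the capacity
carriers of~\cite{AO}, and they yield an inequality of the same type. For toric
manifolds, the sum below corresponds to the Minkowski sum of moment polytopes.

\begin{corollary}\label{cor-BM}
If $\omega_1,\omega_2$ are K\"ahler forms on a uniruled projective manifold
$X$, then
$$\cst(X,\omega_1+\omega_2)\ge\cst(X,\omega_1)+\cst(X,\omega_2).$$
Equality holds if and only if a single free rational curve has least area for
both forms.
\end{corollary}

Our proof gives no bound on the number of added dimensions, and no new
information on $c_B(M)$ itself.

The proof starts from the duality between taming forms and closed positive
currents, due to Sullivan~\cite{Su} (see also~\cite{HL}), and from the relation
between balls and blow-ups in~\cite{MP}. If a ball does not embed, there is a
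closed positive current with a large Lelong number. Such a current need not be
a curve. We use the added coordinates to solve equations $\db w=\beta$ along
it, by the graph construction of~\cite{G}. On a compact Riemann surface all
these equations are solvable only in genus zero. The main work is to show that
an extremal current on which all of them are solvable comes from a sphere. Our
use of meromorphic functions of small degree for this purpose was suggested by
Hersch's eigenvalue estimate~\cite{He}.

\medskip
\noindent{\bf Structure of the paper:} Section~\ref{sec-ing} constructs the
extremal current and states its properties. Theorem~\ref{MT} is proved in
Section~\ref{sec-proof}, and its consequences in Section~\ref{sec-cor}. One
technical lemma is postponed to Section~\ref{sec-lemma}.

\section{The Main Ingredient}\label{sec-ing}

In this section $M,J,p$ are as in Theorem~\ref{MT}, the structure $J$ is
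integrable near $p$, and $c$ is a real number with $c>\cst(M)$. We write
$X\lesssim Y$ if $X\le CY$, with $C$ independent of the small parameters under
discussion.

We regard forms as functions of a tangent vector $v$. A $2$-form $\tau$ stands
for $\tau(v,Jv)$. For a complex $1$-form $\alpha$ we put
$|\alpha|^2=\frac12(|\alpha(v)|^2+|\alpha(Jv)|^2)$. For a complex function $f$
we then have
$$|df|^2=|\partial f|^2+|\db f|^2,\qquad
\Jac f:=f^*(dx\wedge dy)=|\partial f|^2-|\db f|^2 .$$

\subsection{Twisted Products}

We define by induction finite sets $A$, called {\it levels}, and almost complex
manifolds $N_A$ with a base point $p_A$ and a Hermitian norm $\|v\|$. The empty
set is a level, with $N_\emptyset=M$, $p_\emptyset=p$ and
$\|v\|^2=\omega(v,Jv)$.

A {\it twist} over $A$ is a smooth $(0,1)$-form $\beta$ on $N_A$ which vanishes
near $p_A$ and satisfies $|\beta|\lesssim\|v\|$. A level is a finite set $A$ of
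pairs $b=(A_b,\beta_b)$, where $A_b\subset A$ is a level obtained at an earlier
stage and $\beta_b$ is a twist over $A_b$. We put $N_A=M\times\C^A$, with
coordinates $w=(w_b)$ on $\C^A$, and $p_A=(p,0)$. The structure $J$ on $N_A$
is determined by requiring the projection to $M$ to be holomorphic, and
$$dw_b\circ J=i\,dw_b-2i\beta_b,\qquad\text{that is,}\qquad \db w_b=\beta_b .$$
Finally, $\|v\|^2=\omega+\sum_b|\partial w_b|^2$. We omit pull-backs from the
notation.

A union of two levels is a level. If $A\subset A'$, then the projection
$N_{A'}\to N_A$ is holomorphic, and $A'$ can be reached from $A$ one element at
a time. To {\it add} a twist $\beta$ over $A$ means to pass to the level
$A\cup\{(A,\beta)\}$. The structure $J$ is integrable near $p_A$, and the $w_b$
are holomorphic there.

Choosing constants $\eps_b>0$ successively, we can make the symplectic form
$$\omega_A=\omega+\sum_b\eps_b\Jac w_b$$
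uniformly comparable with $\|v\|^2$. In particular it tames $J$. Note that
$(N_A,\omega_A)$ is symplectomorphic to the standard product $M\times\C^{|A|}$.

\subsection{Cycles}

A {\it test function} is a Borel function $h$ on $TN_A$ with
$h(\lambda v)=|\lambda|^2h(v)$ for $\lambda\in\C$. Let $T$ be a finite positive
measure on the bundle of complex tangent lines of $N_A$. We write $\int h\,dT$,
or $\int h$, for the integral of $h/\|v\|^2$. We call $T$ a {\it cycle} if
$\int d\alpha=0$ for every compactly supported $1$-form $\alpha$. By $\supp T$
we mean the support of the image of $T$ in $N_A$. For the projection $\Pi$ to a
lower level, $\Pi_*T$ is defined by $\int h\,d(\Pi_*T)=\int h\circ d\Pi\,dT$.

Cutting off at $|w|\approx R$ and letting $R\to\infty$ gives {\it Stokes'
formula}: $\int d\alpha=0$ for every smooth real $1$-form $\alpha$, defined
near $\supp T$, such that $|\alpha|\lesssim(1+|w|)\|v\|$ and the negative part
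of $d\alpha$ is integrable. Hence push-forwards of cycles are cycles, and
\begin{equation}\label{energy}
\int|\partial w_b|^2=\int|\beta_b|^2,\qquad
\int\|v\|^2\le C_A\int\omega_A=C_A\int\omega .
\end{equation}
Moreover, $\supp T$ lies over $\supp\Pi_*T$. It suffices to see this when $\Pi$
forgets one coordinate $w_b=x+iy$. If $\varphi\ge0$ has compact support outside
$\supp\Pi_*T$, then almost every vector over $\supp\varphi$ is vertical.
Stokes' formula for $\varphi\,(x\,dy-y\,dx)$ gives
$\int\varphi|\partial w_b|^2=0$, as required.

Where $J$ is integrable, a cycle defines a closed positive current of
bidimension $(1,1)$. We use the following facts about such currents
(see~\cite[Chapter III]{D}). In holomorphic coordinates $z$ centered at $x$,
the ratio $(\pi r^2)^{-1}\int_{|z|\le r}|dz|^2$ is non-decreasing in $r$. Its
limit at $0$, the {\it Lelong number} $\nu(T,x)$, is independent of the
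coordinates. It is additive and upper semicontinuous in $T$. By Siu's
theorem~\cite{Si}, the current is a countable sum
\begin{equation}\label{siu}
\sum_i\theta_i[C_i]+R,
\end{equation}
where $\theta_i>0$, the $C_i$ are distinct irreducible curves, and the closed
positive current $R$ has no mass on curves and has a positive Lelong number at
only countably many points.

We write $\nu(T)=\nu(T,p_A)$. Let $T$ be a cycle on the level $A\cup\{b\}$, and
let $\{|z|<r\}$ be a coordinate ball about $p_A$ on which $\beta_b=0$.
Monotonicity in the coordinates $(z,w_b/t)$ gives, for all $t>0$,
\begin{equation}\label{pin}
\int_{|z|<r,\ |w_b|<tr}\bigl(|dz|^2+t^{-2}|dw_b|^2\bigr)\ge\pi r^2\nu(T).
\end{equation}
Letting $t\to\infty$, we see that $\nu(\Pi_*T)\ge\nu(T)$.

\subsection{The Extremal Cycle}

Limits in $j$ are taken along a fixed free ultrafilter whenever necessary.

\begin{proposition}\label{main-prop}
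There are cycles $T_A$ on $N_A$, one for each level, such that:
\begin{enumerate}
\item[(i)] If $A\subset A'$, then $T_A$ is the push-forward of $T_{A'}$.
\item[(ii)] $\int\omega\le c$ and $\inf_A\nu(T_A)=1$.
\item[(iii)] If $f_j:N_{A_j}\to[0,1]$ are smooth and $\int|df_j|^2\to0$, then
there is a constant $\kappa$ such that $\int f_jh\to\kappa\int h$ for every
integrable test function $h$ on every level.
\end{enumerate}
\end{proposition}

By (i), an integral can be computed on any level on which its integrand is
defined. We first treat a single level.

\begin{lemma}\label{one-level}
Each $N_A$ carries a cycle $T$ with $\int\omega\le c$ and $\nu(T)\ge1$.
\end{lemma}

\begin{proof}
Let $z$ be holomorphic coordinates at $p_A$, let $\omega_0=|dz|^2$ be the
standard form, and let $\lambda_0$ be its radial primitive. For small $r$ put
$B_r=\{|z|\le r\}$ and $\tau=c\,\omega_0/(\pi r^2)$. We claim that there is no
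compactly supported $1$-form $\alpha$ for which $\Omega=\omega_A+d\alpha$ tames
$J$ and $\Omega-\tau$ tames $J$ on $B_r$.

Suppose there is. Fix $c'<c$ and $\eps>0$, and let $s$ be small. Choose a
smooth function $g$ on $[0,r]$, with $g'(t)>0$ for $t>0$, equal to $c't^2/s^2$
on $[0,s]$ and to $ct^2/r^2$ near $r$. Then
$$\tau'=d\Bigl(\frac{g(|z|)}{\pi|z|^2}\,\lambda_0\Bigr)$$
is a K\"ahler form on $B_r$, equal to $\tau$ near the boundary. Let $\mu$ be a
primitive of $\Omega-\tau$ on $B_r$ which vanishes at $0$. Let $\psi$ be a
cut-off function supported in $B_s$ and equal to $1$ on $B_{(1-\eps)s}$, with
gradient $O(1/(\eps s))$. On $B_r$ replace $\Omega$ by
$$\Omega'=(\Omega-\tau)+\tau'-d(\psi\mu).$$
The last term is bounded independently of $s$, whereas
$\tau'=c'\omega_0/(\pi s^2)$ on $B_s$. So $\Omega'$ tames $J$ for small $s$.
With this form, $B_{(1-\eps)s}$ is a standard ball of capacity $(1-\eps)^2c'$.
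The segment from $\omega_A$ to $\Omega'$ consists of taming forms, and their
differences have compactly supported primitives. Moser's argument gives
$c_B(N_A,\omega_A)\ge(1-\eps)^2c'$. Since $c'$ and $\eps$ are arbitrary, this
contradicts $c>\cst(M)$ and proves the claim.

Consider the functions
$G_\alpha=(\omega_A+d\alpha-\mathbf 1_{B_r}\tau)/\omega_A$ on the one-point
compactification of the bundle of complex lines. They are lower semicontinuous
and equal $1$ near infinity. By the claim, $\min G_\alpha\le0$ for each
$\alpha$. By the minimax theorem, there is a probability measure against which
every $G_\alpha$ has non-positive integral. Since the $\alpha$ form a vector
space, this measure defines a non-zero cycle with
$\int\omega_A\le\int_{B_r}\tau$. Normalize it so that
$\int_{B_r}|dz|^2=\pi r^2$. Then $\int\omega_A\le c$, and by monotonicity
$\int_{B_t}|dz|^2\ge\pi t^2$ for all $t\ge r$ within the chart. Any limit of
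these cycles as $r\to0$, in the vague topology, has the required properties.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{main-prop}.}]
Let $\mathcal K$ be the set of families of cycles $(T_A)$ such that
$$\int\omega\,dT_A\le c,\qquad \nu(T_A)\ge1,\qquad
\Pi_*T_{A'}\le T_A\quad(A\subset A').$$
Push-forward is lower semicontinuous in the vague topology, so these conditions
are closed. By~\eqref{energy} and Tychonoff's theorem, $\mathcal K$ is compact
and convex. Any finitely many of the conditions are satisfied by the
push-forwards of a cycle given by Lemma~\ref{one-level}. Hence $\mathcal K$ is
non-empty. Let $c_0>0$ be the minimum of $\int\omega\,dT_\emptyset$ on
$\mathcal K$.

Every minimizer satisfies (i). Indeed, for fixed $A'$, the push-forwards of
$T_{A\cup A'}$ to $N_A$ form another element of $\mathcal K$. Therefore
$\int\omega\,dT_{A'}=c_0$ for all $A'$. The cycle $T_A-\Pi_*T_{A'}$ then has
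zero $\omega$-area, and vanishes by~\eqref{energy}.

For a family of cycles $S$ satisfying (i), the numbers $\nu(S_A)$ decrease as
$A$ grows. So $\nu(S):=\inf_A\nu(S_A)$ is additive in $S$. By rescaling,
\begin{equation}\label{ratio}
\int\omega\,dS\ge c_0\,\nu(S).
\end{equation}
In particular, minimizers have $\nu=1$. By the Krein--Milman theorem, the set of
minimizers has an extreme point $T$. It satisfies (i) and (ii).

Let $S$ be a family of cycles satisfying (i), with $0\le S\le T$.
Inequality~\eqref{ratio} is an equality for $T$, and hence for both $S$ and
$T-S$. If neither vanishes, both are multiples of minimizers. Since $T$ is
extreme, in all cases $S=\kappa T$ for a constant $\kappa$.

Now let $f_j$ be as in (iii), and put $\int h\,dS_A=\lim_j\int f_jh$. These
measures satisfy (i) and $0\le S\le T$. They are cycles, because
$\int f_j\,d\alpha=-\int df_j\wedge\alpha\to0$. This proves (iii).
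\end{proof}

We fix the family $T$ for the rest of the argument. The next lemma is proved in
Section~\ref{sec-lemma}.

\begin{lemma}\label{tech-lemma}
Let $U\subset N_A$ be an open set with holomorphic coordinates. On $U$, the
current $T_A$ is a locally finite sum $\sum\theta_i[C_i]$ of holomorphic curves
with weights $\theta_i\ge1$.
\end{lemma}

We shall also need property (iii) on thin neighborhoods of the level sets of a
holomorphic function. Fix a smooth radial probability density $k$ on $\C$,
supported in $\{\frac12<|s|<1\}$, and put $K(t)=\int_{|s|<t}k$. Given a
holomorphic function $\zeta$ and $a\in\C$, write
$$\sigma_\rho(g)=\int g\,\rho^{-2}k\Bigl(\frac{\zeta-a}{\rho}\Bigr)|d\zeta|^2 .$$

\begin{lemma}\label{slice-lemma}
Let $\varphi$ be a smooth function on $N_A$, bounded together with $d\varphi$.
Let $\zeta$ be a holomorphic map to $\CP^1$, defined near
$Q=\supp\varphi\cap\supp T_A$. Suppose that $|d\zeta|\lesssim\|v\|$ on
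$Q\cap\{|\zeta-a|\le1\}$, and that
$$\int_{Q\cap\{|\zeta-a|<\rho\}}\|v\|^2\,dT_A\lesssim\rho^2\qquad(0<\rho\le1).$$
Then $\sigma(\varphi)=\lim_{\rho\to0}\sigma_\rho(\varphi)$ exists, and
$|\sigma_\rho(\varphi)-\sigma(\varphi)|\lesssim\rho\|d\varphi\|_\infty$.
Moreover, if $f_j$ and $\kappa$ are as in (iii), $\rho_j\to0$, and
$\log(1/\rho_j)\int|df_j|^2\to0$, then
$\sigma_{\rho_j}(\varphi f_j)\to\kappa\,\sigma(\varphi)$.
\end{lemma}

\begin{proof}
Let $\rho<\rho'\le\frac12$ and $0\le f\le1$. Apply Stokes' formula to
$$\frac{\varphi f}{2\pi}\Bigl(K\bigl(|\zeta-a|/\rho\bigr)
-K\bigl(|\zeta-a|/\rho'\bigr)\Bigr)\,d\arg(\zeta-a).$$
Summing over dyadic shells, we obtain
\begin{align*}
|\sigma_\rho(\varphi f)-\sigma_{\rho'}(\varphi f)|
&\lesssim\int_{\rho/2<|\zeta-a|<\rho'}|d(\varphi f)|\frac{|d\zeta|}{|\zeta-a|}\\
&\lesssim\rho'\|d\varphi\|_\infty
+\|\varphi\|_\infty\Bigl(\log\frac1\rho\int|df|^2\Bigr)^{1/2}.
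\end{align*}
The case $f=1$ gives the first assertion. For the second, take $f=f_j$ and
$\rho=\rho_j$. Let $j\to\infty$ using (iii), and then let $\rho'\to0$.
\end{proof}

\section{Proof of the Main Result}\label{sec-proof}

\begin{proof}[{\bf Proof of Theorem~\ref{MT}.}]
We may assume that $\cst(M)<\infty$. Fix $c>\cst(M)$. We must find a $J$-sphere
through $p$ of area at most $c$. Until the last step, we assume that $J$ is
integrable near $p$ and use the family $T$ of Section~\ref{sec-ing}.

\medskip
\noindent{\bf First step: a meromorphic function.}
By (ii), there is a level $A$ with $\nu(T_A)<2$. Lemma~\ref{tech-lemma} shows
that $T_A=\theta[C]$ near $p_A$, where $C$ is a smooth disc through $p_A$ and
$1\le\theta<2$.

This description persists when a twist is added. More precisely:

\smallskip
\noindent$(*)$ {\it Over a neighborhood of $p_A$, the cycle on the new level is
$\theta$ times the graph of a holomorphic function on $C$ which vanishes at
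$p_A$.}

\smallskip
\noindent To see this, let $B$ be a small ball about $p_A$ on which the twist
vanishes. By Lemma~\ref{tech-lemma}, the new cycle is a sum of curves with
weights at least $1$ on $B\times\C$. These curves lie over $C$. None is
vertical, since the mass is finite, so their projections to $C$ are open maps.
By (i), the total weight over almost every point of $C\cap B$ is $\theta<2$.
Hence there is at most one point over each point of $C\cap B$, and the local
degree there is one. The new base point belongs to the support, by (ii). This
proves $(*)$.

Let $\zeta$ be a holomorphic function near $p_A$ which restricts to a
coordinate on $C$ centered at $p_A$. Let $\chi$ be a cut-off function with
small support, equal to $1$ near $p_A$. The set $C\cap\supp d\chi$ is compact
and avoids $\{\zeta=0\}$. Hence there is a compactly supported twist which
equals $\db\chi/\zeta$ near $\supp T_A$. Add it, and call the new level $A_1$
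and the new coordinate $w_1$. Then
$$F=\chi/\zeta-w_1$$
is a holomorphic map from a neighborhood of $\supp T_{A_1}$ to $\CP^1$. By
$(*)$, its only pole on the support is a simple pole at the base point, on a
disc $C_1$ of weight $\theta$. On the support, outside a neighborhood of this
point, $|dF|\lesssim\|v\|$.

For $q\in C_c^\infty(\C)$, choose a primitive $\lambda$ of $q\,dx\wedge dy$
which equals $(\int q)\,d\arg/2\pi$ near infinity. Stokes' formula for
$F^*\lambda$, with a small disc about the pole removed, gives
$\int q(F)|dF|^2=\theta\int q$. We can therefore disintegrate
\begin{equation}\label{disint}
|dF|^2\,T_{A_1}=\theta\int_\C\mu_s\,ds,
\end{equation}
where $ds$ is Lebesgue measure and $\mu_s$ is a probability measure over
$\{F=s\}$.

\medskip
\noindent{\bf Second step: the slices project to points of $M$.}
Let $f:M\to[\frac13,\frac23]$ be smooth and constant near $p$. Almost every
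$a\in\C$ is a Lebesgue point of $s\mapsto\mu_s(f)$ and of
$s\mapsto\mu_s(f^2)$, and satisfies
$\int_{|F-a|<\rho}\|v\|^2\,dT_{A_1}\lesssim\rho^2$. Fix such an $a$. We show
that $f$ is constant $\mu_a$-almost everywhere.

For small $\rho$, add a twist over $A_1$ which near the support equals
$$\beta=K\bigl(|F-a|/\rho\bigr)\frac{\db f}{F-a}.$$
By~\eqref{energy}, the new coordinate $w$ satisfies
$\int|dw|^2\lesssim\log(1/\rho)$. Put
$$h=f-(F-a)w .$$
By $(*)$, applied to $A_1$, the function $w$ is holomorphic on the disc through
the new base point and vanishes at its center. So $h$ has no pole on this disc.
After changing $h$ off the support, we may regard it as smooth near the
support. The cycle is tangent to the disc, so this change does not affect our
integrals.

Almost everywhere $\db h=\bigl(1-K(|F-a|/\rho)\bigr)\db f$, and hence
$\int|\db h|^2\lesssim\rho^2$. The differential $dh$ grows at most linearly in
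the coordinates $w_b$. Stokes' formula therefore gives $\int q(h)\Jac h=0$ for
$0\le q\in C_c^\infty(\C)$. Letting $q$ increase to $1$, we get
\begin{equation}\label{h-energy}
\int|dh|^2=2\int|\db h|^2\lesssim\rho^2 .
\end{equation}
Differentiating the definition of $h$ gives
$$(f-h)\,dF=(F-a)\,d(f-h)-(F-a)^2\,dw .$$
Consequently, with $\sigma_\rho$ defined by $F$ and $a$,
\begin{equation}\label{h-close}
\sigma_\rho(|f-h|^2)\lesssim\int_{|F-a|<\rho}|d(f-h)|^2+\rho^2\int|dw|^2
\lesssim\rho^2\log\frac1\rho .
\end{equation}

Let $\Psi:\R\to[0,1]$ be smooth, Lipschitz, and equal to the identity on
$[\frac13,\frac23]$. For a sequence $\rho_j\to0$, let $f_j$ be the
corresponding functions $\Psi({\rm Re}\,h)$. By~\eqref{h-energy},
Lemma~\ref{slice-lemma} applies to them with $\varphi=1$ and with $\varphi=f$.
It gives $\sigma_{\rho_j}(\varphi f_j)\to\kappa\theta\mu_a(\varphi)$.
By~\eqref{h-close}, the same limit equals $\theta\mu_a(\varphi f)$. Thus
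$\mu_a(f)=\kappa$ and $\mu_a(f^2)=\kappa^2$, so $f$ has zero variance.

Countably many such functions $f$ separate the points of $M$. Hence, for almost
every $s$, the measure $\mu_s$ projects to a single point $u(s)\in M$.

\medskip
\noindent{\bf Third step: the map $u$ is a sphere.}
Let $\Pi$ be the projection to $M$. For a vector $v$ with $dF(v)\ne0$, put
$\xi=d\Pi(v/dF(v))$, where the complex scalar acts through $J$. This depends
only on the complex line of $v$. Let $\xi_s\in T_{u(s)}M$ be the $\mu_s$-mean
of $\xi$. By Jensen's inequality and~\eqref{disint},
\begin{equation}\label{area}
\theta\int_\C\omega(\xi_s,J\xi_s)\,ds\le\int\omega\le c .
\end{equation}
For $f\in C^\infty(M,\R)$ and $q\in C_c^\infty(\C)$, Stokes' formula for
$f\,q(F)\,dF$ reads
$$\int_\C q(s)\,\db f(\xi_s)\,ds
=-\int_\C f(u(s))\,\frac{\partial q}{\partial\bar s}\,ds .$$
Thus, writing $s=x+iy$, we have $\partial_xu=\xi_s$ and $\partial_yu=J\xi_s$
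in the weak sense. By~\eqref{area}, $u$ is a weakly $J$-holomorphic map of
class $W^{1,2}(\CP^1,M)$, with area at most $c/\theta\le c$.

Such a map is smooth. Indeed, it minimizes the conformally invariant functional
$\frac12\int|\partial_yu-J\partial_xu|^2$, which is the Dirichlet energy minus
the integral of a $2$-form. Critical points of such functionals, with closed
target, are continuous by Rivi\`ere's theorem~\cite{Ri}. Elliptic regularity
then applies.

For large $|s|$, the disc $C_1$ accounts for the whole mass of $\mu_s$. Hence
$u(\infty)=p$. It remains to exclude $u\equiv p$. The mass of $T_\emptyset$ in
the $r$-ball about $p$ is $O(r^2)$. So there are logarithmic cut-off functions
$f_j$ on $M$, decreasing to the indicator of $\{p\}$, with
$\int|df_j|^2\to0$. Testing (iii) on $M$ gives $\kappa=0$. Testing it on
$N_{A_1}$ then shows that $T_{A_1}$ has no mass over $p$. By~\eqref{disint},
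$u$ is not identically $p$.

\medskip
\noindent{\bf Fourth step: general $J$.}
In a chart centered at $p$, write $J=P^{-1}iP$ with $P(p)={\rm Id}$. Cutting
off $P-{\rm Id}$ near $p$ gives tame structures $J_j$, integrable near $p$,
which converge uniformly to $J$. Each has a sphere through $p$ of area at most
$c$. Gromov's compactness theorem holds for uniformly convergent almost complex
structures~\cite{IS}. It yields a connected nodal $J$-curve of genus zero
through $p$, with area in $(0,c]$. One of its non-constant components passes
through $p$.
\end{proof}

\section{Corollaries of the Main Theorem}\label{sec-cor}

\begin{proof}[{\bf Proof of Theorem~\ref{MT2}.}]
Let $Y=M\times\C^m/R\mathbb Z^{2m}$. A ball in $Y\times\C^l$ lifts to
$M\times\C^{m+l}$, so Theorem~\ref{MT} gives $a(Y)\le\cst(Y)\le\cst(M)$.
Conversely, a closed ball in $M\times\C^m$ embeds into $Y$ for large $R$. Its
capacity is at most $a(Y)$ by~\eqref{gromov}.
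\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor-top}.}]
For a generic tame $J$, the simple $J$-spheres in a class $A$, with one marked
point, form a manifold of dimension $\dim M+2c_1(A)-4$
(see~\cite[Chapter 3]{MS}). Hence some point $p$ lies on no simple sphere with
$c_1\le1$. Every sphere through $p$ covers a simple one, which has no larger
area and has $c_1\ge2$. Now apply Theorem~\ref{MT}.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor-proj}.}]
Let $a$ be the least area of a free rational curve, with $a=\infty$ if there is
none. If finite, it is attained, since curves of bounded area lie in finitely
many homology classes. Every rational curve through a very general point of $X$
is free~\cite[II.3.11]{K1}. So Theorem~\ref{MT} gives $\cst(X)\ge a$.

For the converse we use the following known result: the symplectic radius of a
uniruled projective manifold with a K\"ahler form is at most the least area of
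a free rational curve~\cite{BC}. It follows from Gromov's argument and the
non-vanishing of a Gromov--Witten invariant, proved by Koll\'ar and
Ruan~\cite{K2,Ru}. A closed ball in $X\times\C^m$ embeds into
$X\times(\CP^1)^m$ when the last factors have large area. If $a<\infty$, this
product contains a free curve of area $a$, and so the ball has capacity at most
$a$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor-BM}.}]
The set of free curves does not depend on the K\"ahler form, and area is
additive in the form. Evaluate $\omega_1$ and $\omega_2$ on a free curve of
least area for $\omega_1+\omega_2$, and use Corollary~\ref{cor-proj}. This
gives the inequality and the equality case.
\end{proof}

\section{Proof of Lemma~\ref{tech-lemma}}\label{sec-lemma}

The idea is that a small piece of a slice of $T_A$ is the polar set of an
almost meromorphic function of small degree. This function vanishes at the base
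point, where the Lelong number is at least $1$, so its degree cannot be less
than $1$.

\medskip
\noindent{\bf First step: reduction to a statement about slices.}
Let $z$ be the coordinates on $U$. The function $1/|s|$ is locally integrable
on $\C$. By Fubini's theorem, for almost every linear function $\zeta$ of $z$
the measure
$$\mathfrak m=\frac{|dz|^3}{|d\zeta|}\,T_A$$
is locally finite on $U$. Fix such a $\zeta$. Almost every $a\in\C$ satisfies
\begin{equation}\label{good}
\mathfrak m\bigl(Q\cap\{|\zeta-a|<\rho\}\bigr)\le C_Q\,\rho^2
\qquad\text{for all compact }Q\subset U\text{ and all }\rho .
\end{equation}
The same bound then holds for $|dz|^2T_A$. For such an $a$, the limit $\sigma$
of Lemma~\ref{slice-lemma} is a locally finite measure on $U\cap\{\zeta=a\}$,
the slice of $T_A$ at $a$. We shall prove the following.

\medskip
\noindent{\bf Claim.} {\it If $B$ is an open ball with closure in
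$U\setminus\{p_A\}$, and $\sigma(\partial B)=0$, then $\sigma(B)=0$ or
$\sigma(B)\ge1$.}

\medskip
Let us first deduce the lemma. By the Claim, every point $x\ne p_A$ of
$\supp\sigma$ is an atom of mass at least $1$. Let $\varphi$ be a bump function
with $\varphi(x)=1$, supported in the ball of radius $R\rho$ about $x$, with
$\|d\varphi\|_\infty\lesssim1/(R\rho)$. If $R$ is a large constant,
Lemma~\ref{slice-lemma} gives $\sigma_\rho(\varphi)\ge\frac12$ for all small
$\rho$. It follows that $\nu(T_A,x)>0$.

The measure $|d\zeta|^2T_A$ is the integral of the slices over $a$, and
$d\zeta\ne0$ almost everywhere. So on $U$ the cycle is carried by points of
positive Lelong number, and the residual current in~\eqref{siu} vanishes.
For almost every $a$, the slice consists of atoms of mass $\theta_i$ at the
points of $C_i\cap\{\zeta=a\}$. Hence $\theta_i\ge1$ for all $i$. The sum is
locally finite by monotonicity.

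\medskip
\noindent{\bf Second step: an almost meromorphic function.}
We turn to the Claim. Replace $\zeta$ by $\zeta-a$, and suppose that
$D=\sigma(B)$ satisfies $0<D<1$. Let $\chi\ge0$ be the cube of a smooth
function, with $\{\chi>0\}=B$. Then
\begin{equation}\label{cube}
|d\chi|^3\lesssim\chi\,|dz|^3 .
\end{equation}
Let $\eta$ be small, and put $L=\log(1/\eta)$ and $\alpha=\db\chi/\zeta$. Add
the twist
$$\beta=K(|\zeta|/\eta)\,\alpha .$$
By~\eqref{energy} and~\eqref{good}, the new coordinate $w$ satisfies
$\int|dw|^2\lesssim L$.

Let $w'$ be a bounded smooth function of $w$, equal to $w$ for
$|w|\le\Lambda$, with Lipschitz constant independent of $\Lambda$. The error
$E=\db w'-\beta$ is supported in $\{|w|\ge\Lambda\}$, and $|E|\lesssim|dw|$. We
choose $\Lambda\ge1$ so large that $\int|E|^2\le\eta$. Off the set
$Z=\overline B\cap\{\zeta=0\}$, define
$$F=\chi/\zeta-w',\qquad\text{so that}\qquad
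\db F=\bigl(1-K(|\zeta|/\eta)\bigr)\alpha-E .$$
Let $e=|\db F|^2$ where $2|\db F|>|\partial F|$, and $e=0$ elsewhere. Then
\begin{equation}\label{qr}
\Jac F+e\ge0,\qquad |dF|^2\le2(\Jac F+e)+5e .
\end{equation}
We claim that, for small $\eta$,
\begin{equation}\label{e-small}
\int e\le\eta^{1/2}.
\end{equation}

Consider a vector at which $e>4|E|^2$. There $|\zeta|<\eta$ and
$|\db F|\le2|\alpha|$, and therefore $|\partial F|<4|\alpha|$. Since $\chi$ is
real,
$$\frac{\chi|d\zeta|}{|\zeta|^2}
\le|\partial F|+|\alpha|+|\partial w'|\le5|\alpha|+|\partial w'| .$$
If $|\alpha|\le\eta^{1/3}|\partial w'|$, then
$e\le4\eta^{2/3}|\partial w'|^2$. Otherwise
$\chi|d\zeta|/|\zeta|^2\le6\eta^{-1/3}|\alpha|$, and~\eqref{cube} gives
$$e\le4|\alpha|^2
\le24\,\eta^{-1/3}\frac{|\alpha|^3|\zeta|^2}{\chi|d\zeta|}
\lesssim\eta^{-1/3}\,\frac1{|\zeta|}\,\frac{|dz|^3}{|d\zeta|}.$$
By~\eqref{good}, the integral of $1/|\zeta|$ against $\mathfrak m$ over
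$\overline B\cap\{|\zeta|<\eta\}$ is $O(\eta)$. Altogether
$\int e\lesssim\eta+\eta^{2/3}L+\eta^{2/3}$, which proves~\eqref{e-small}.

\medskip
\noindent{\bf Third step: the degree of $F$ is at most $D$.}
Fix a cut-off function $\tilde\chi$ with compact support in
$U\setminus\{p_A\}$, equal to $1$ near $\overline B$. Put
$$K_\delta=K(|\zeta|/\delta),\qquad
\psi_\delta=1-\tilde\chi(1-K_\delta).$$
Each $\psi_\delta$ vanishes near $Z$. As $\delta\to0$, these functions increase
to $\psi_0=1-\tilde\chi\mathbf 1_{\{\zeta=0\}}$. We show that every radial
$q\in C_c^\infty(\C)$ with $q\ge0$ satisfies
\begin{equation}\label{degree}
\int\psi_0\,q(F)(\Jac F+e)\le D\int_\C q+\eta^{1/2}\max q .
\end{equation}
In this step the implied constants may depend on $\eta$, $\Lambda$ and $q$, but
not on $\delta$.

Normalize $\int q=1$. Let $\lambda=H(|s|)\,d\arg s/2\pi$ be the radial
primitive of $q\,dx\wedge dy$. Then $0\le H\le1$ and $H(t)/t\lesssim1/(1+t)$.
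By Stokes' formula,
$$\int\psi_\delta\,q(F)\Jac F=-\int d\psi_\delta\wedge F^*\lambda .$$
The form $d\psi_\delta$ is bounded in $L^2$, and is supported in
$\{|\zeta|\le\delta\}$. Its part on $\{\zeta=0\}$ is a multiple of
$d\tilde\chi$, which vanishes almost everywhere there by~\eqref{good}. Hence
$\int|d\psi_\delta||dw|\to0$. On $\{\chi=0\}$ we have
$|F^*\lambda|\lesssim|dw|$, so this set contributes $o(1)$.

On $B$ we have $d\psi_\delta=dK_\delta$, and
$$dF=-F\,\frac{d\zeta}{\zeta}+\frac{d\chi-w'\,d\zeta}{\zeta}-dw'.$$
Since $w'$ is bounded, on the support of $dK_\delta$ this gives
$$F^*\lambda=-H(|F|)\,\frac{d\arg\zeta}{2\pi}
+O\Bigl(\frac{|dz|}{\delta(1+|F|)}+|dw|\Bigr).$$
The main term contributes
$\sigma_\delta(\mathbf 1_BH(|F|))\le\sigma_\delta(\mathbf 1_B)$, which tends to
$D$. The term $|dw|$ contributes $o(1)$. For the remaining term, note that
$|dK_\delta|^2\lesssim\delta^{-2}k(\zeta/\delta)|d\zeta|^2$. By the
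Cauchy--Schwarz inequality and~\eqref{good}, its contribution is at most a
constant times
$$\sigma_\delta\bigl(\mathbf 1_B(1+|F|)^{-2}\bigr)^{1/2}.$$
This tends to $0$. Indeed, $F\to\infty$ uniformly on
$\{\chi\ge\eps,\ |\zeta|\le\delta\}$ as $\delta\to0$, while
$\sigma(\overline B\cap\{\chi\le\eps\})\to\sigma(\partial B)=0$ as
$\eps\to0$. Now~\eqref{degree} follows from~\eqref{e-small} and monotone
convergence.

Combining~\eqref{degree} with~\eqref{qr}, we also get
\begin{equation}\label{F-energy}
\int\psi_0\,q(F)|dF|^2\le2D\int_\C q+7\eta^{1/2}\max q .
\end{equation}

\medskip
\noindent{\bf Fourth step: the contradiction.}
Put $t=\eta^{1/10}$. Choose a smooth function $g:\R\to[0,1]$ which is $0$ on
$(-\infty,\log t]$ and $1$ on $[0,\infty)$, with $0\le g'\le20/L$. Let
$\ell(\zeta)$ be a logarithmic cut-off function, equal to $1$ for
$|\zeta|\le\eta^2$ and to $0$ for $|\zeta|\ge\eta$. The function
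$\psi=1-\tilde\chi\ell$ satisfies $\psi\le\psi_0$, and
$\int|d\psi|^2\lesssim1/L$ by~\eqref{good}. Define the smooth function
$$f=\psi\cdot g(\log|F|).$$
Apply~\eqref{F-energy} to $q(s)=g'(\log|s|)/(2\pi|s|^2)$, which has integral
$1$ and maximum $O(\eta^{-1/5})$. It follows that
$$\int|df|^2\lesssim1/L .$$
Let $\eta\to0$ along a sequence, and let $\kappa$ be the constant which (iii)
assigns to these functions. We show that $\kappa<1$ and that $\kappa=1$.

Let $z'$ be holomorphic coordinates centered at $p_A$. Fix $r<1$ such that the
ball $\{|z'|<r\}$ avoids $\overline B$, and fix $D<D'<1$. On the set
$$W=\{|z'|<r,\ |w|<tr\}$$
the function $F=-w$ is holomorphic, and $f=0$. We may take $r$ so small that
$\psi_0=1$ on $W$. Apply~\eqref{degree} with $0\le q\le1$ equal to $1$ on the
disc of radius $tr$ and supported in a slightly larger disc. This gives
$$t^{-2}\int_W|dw|^2\le D'\pi r^2+\eta^{3/10}.$$
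The Lelong number on the new level is at least $1$. So by~\eqref{pin},
$$\int_{|z'|<r}(1-f)|dz'|^2\ge\int_W|dz'|^2\ge(1-D')\pi r^2-\eta^{3/10}.$$
Passing to the limit, we find $\kappa<1$.

Next put $\rho=1/L$, and consider the shell $S=\{\rho/2<|\zeta|<\rho\}$. There
$\psi=1$, so $f=1$ unless $|F|<1$. Moreover,
$$\chi\frac{|d\zeta|}{|\zeta|^2}\le|dF|+|dw'|+\frac{|d\chi|}{|\zeta|}.$$
Square this inequality and integrate it over $B\cap S\cap\{|F|<1\}$. The three
terms on the right contribute $O(1)$, $O(L)$ and $O(1)$, by~\eqref{F-energy},
\eqref{energy} and~\eqref{good} respectively. Therefore
$$\sigma_\rho\bigl(\chi^2(1-f)\bigr)\lesssim\rho^2L\longrightarrow0 .$$
On the other hand, $\log(1/\rho)\int|df|^2\lesssim(\log L)/L\to0$. By
Lemma~\ref{slice-lemma}, the same quantity tends to $(1-\kappa)\sigma(\chi^2)$.
Since $\sigma(\chi^2)>0$, we get $\kappa=1$. This contradiction proves the
Claim, and with it the lemma.\hfill$\square$

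\end{document}
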